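\documentclass[10pt]{amsart}
\usepackage[margin=3.3cm]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\Kos}{\mathrm{Kos}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

\newtheorem{pr}{Proposition}[section]
\newtheorem{thm}[pr]{Theorem}
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[pr]{Definition}
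\numberwithin{equation}{section}

\begin{document}

\title[Non-degeneration for fiber powers]{Non-degeneration of the Hodge-to-de Rham spectral sequence for fiber powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to S$ be a smooth projective family over a number field, with projective base of dimension $m$ and generically finite period map. We show that, modulo almost every prime, the Hodge-to-de Rham spectral sequence of the $n$-fold fiber power of $X$ over $S$ fails to degenerate for all large $n$. Asymptotically, at most a fraction $p^{-m}$ of its first page survives, where $p$ is the residue characteristic, and this constant is optimal. Over a curve we obtain asymptotic formulas for Hodge and de Rham cohomology in every characteristic.

We also show that the torsion in the crystalline cohomology of these varieties grows faster than the whole mod $p$ singular cohomology of their lifts. The proof reduces to linear algebra at the generic point of $S$, where the factor $p^m$ appears as the degree of the Azumaya algebra of differential operators.
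\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The main results.}
Let $k$ be an algebraically closed field of characteristic $p$. For a smooth proper variety $Y$ over $k$ put
\[
h_{\dR}(Y)=\sum_i\dim H^i_{\dR}(Y/k),\qquad h_{\Hdg}(Y)=\sum_{i,j}\dim H^j(Y,\Omega^i_Y).
\]
One has $h_{\dR}(Y)\leq h_{\Hdg}(Y)$, with equality exactly when the Hodge-to-de Rham spectral sequence degenerates at its first page. Deligne and Illusie \cite{DI} proved equality when $Y$ lifts to $W_2(k)$ and $\dim Y\leq p$. Petrov \cite{Pet23} showed that the bound on the dimension cannot be dropped. His example approximates the classifying stack of a carefully chosen finite flat group scheme.

Degeneration does hold in all dimensions for quasi-$F$-split varieties \cite{Pet25} and for several other classes \cite{IY}. One might therefore hope that it holds, or nearly holds, for the liftable varieties that occur in classical Hodge theory. We show that it does not. For high fiber powers of Kodaira fibrations, of universal abelian schemes over compact Shimura varieties, and of similar families, the differentials asymptotically kill at least half of Hodge cohomology.

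For a morphism $X\to S$ we write $X^n=X\times_S\dots\times_SX$ for the $n$-fold fiber power.

\begin{thm}[Corollary \ref{cor: number field}, Proposition \ref{pr: Shimura}]\label{intro: number field}
Let $X\to S$ be a smooth projective morphism with connected fibers between smooth projective geometrically connected varieties over a number field. Suppose that $m=\dim S\geq 1$ and that the period map of the family is an immersion at some point of $S(\bC)$. Then for all but finitely many primes of the number field, the fiber powers $X_0^n$ of the reduction $X_0\to S_0$ over $k=\overline{\bF}_p$ lift to $W(k)$ and satisfy
\[
\limsup_{n\to\infty}\frac{h_{\dR}(X_0^n)}{h_{\Hdg}(X_0^n)}\leq\frac1{p^m}.
\]
In particular, the Hodge-to-de Rham spectral sequence of $X_0^n$ is non-degenerate for all large $n$. For every $p$ and $m$ there is such a family for which the ratio converges to $p^{-m}$.
\end{thm}

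This follows from asymptotic formulas for the numerator and the denominator, in which liftability plays no role.

\begin{definition}\label{def: admissible}
Let $S$ be a smooth connected projective variety of dimension $m\geq1$ over $k$. Let $f:X\to S$ be smooth and proper, with connected fibers of dimension $d\geq1$. Put
\[
H^q=R^qf_*\Omega^\bullet_{X/S},\qquad E^q=\bigoplus_{i+j=q}R^jf_*\Omega^i_{X/S}.
\]
We call $f$ \emph{admissible} if all $E^q$ are locally free, the relative Hodge-to-de Rham spectral sequence degenerates, and at least one of the following holds:
\begin{itemize}
\item[(a)] $m=1$;
\item[(b)] $d=1$ and $f$ has a section;
\item[(c)] for some line bundle $L$ on $X$, the maps $c_1(L)^i:E^{d-i}\to E^{d+i}$ are isomorphisms for all $i\geq 0$;
\item[(d)] $f$ is an abelian scheme and $p>2m$.
\end{itemize}
\end{definition}

For an admissible family, $H=\bigoplus_qH^q$ carries the Gauss--Manin connection and $E=\bigoplus_qE^q$ carries the Kodaira--Spencer Higgs field. We denote their common rank by $b$. The \emph{Griffiths bundle} of the family is
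\[
\lambda=\bigotimes_{i,j}\det(R^jf_*\Omega^i_{X/S})^{\otimes i}.
\]
For a complex of sheaves $G$ on $S$ we write $h^*(G)=\sum_i\dim H^i(S,G)$.

\begin{thm}[Theorem \ref{thm: main}]\label{intro: main}
For an admissible family, as $n\to\infty$,
\begin{align*}
h_{\Hdg}(X^n)&=\frac{2^m}{p^{\rho(E)}}\,h^*(E^{\otimes n})+o(n^{m/2}b^n),\\
h_{\dR}(X^n)&=\frac{2^m}{p^{m+\rho(H)}}\,h^*(H^{\otimes n})+o(n^{m/2}b^n).
\end{align*}
Here $\rho(E)\leq\rho(H)$ are the integers attached to the Higgs field and to the $p$-curvature in Definition \ref{def: rho}. If $\lambda$ is big, then $h_{\Hdg}(X^n)$ and $h_{\dR}(X^n)$ both lie between positive constant multiples of $n^{m/2}b^n$, and $\limsup_n h_{\dR}(X^n)/h_{\Hdg}(X^n)\leq p^{-m}$.
\end{thm}

\subsection{Families over a curve.}
For a vector bundle $V$ of degree $0$ on a curve, let $\sigma(V)$ be the standard deviation of its strong Harder--Narasimhan slopes (Definition \ref{def: sigma}). It vanishes if and only if $V$ is strongly semistable.

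\begin{cor}[Corollary \ref{cor: curve}]\label{intro: curve}
For an admissible family over a curve,
\[
\lim_{n\to\infty}\frac{h_{\Hdg}(X^n)}{b^n\sqrt{8n/\pi}}=\frac{\sigma(E)}{p^{\rho(E)}},\qquad
\lim_{n\to\infty}\frac{h_{\dR}(X^n)}{b^n\sqrt{8n/\pi}}=\frac{\sigma(H)}{p^{1+\rho(H)}}.
\]
Unless every $R^jf_*\Omega^i_{X/S}$ is strongly semistable of degree $0$, the Hodge-to-de Rham spectral sequence of $X^n$ is non-degenerate for all large $n$.
\end{cor}

For example, let $A$ be the universal abelian surface over a compact Shimura curve of genus $g$, reduced modulo any prime $p$ not dividing the discriminant or the level. Its fiber powers are Kuga varieties, and Proposition \ref{pr: Shimura} gives
\begin{equation}\label{eq: Kuga}
h_{\Hdg}(A^n)\sim\frac{g-1}{p}\sqrt{\frac{8n}{\pi}}\,16^n,\qquad
h_{\dR}(A^n)\sim\frac{g-1}{p^2}\sqrt{\frac{8n}{\pi}}\,16^n.
\end{equation}

\subsection{Torsion in crystalline cohomology.}
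Bhatt, Morrow and Scholze \cite{BMS} proved that the mod $p$ Betti numbers of a lift are bounded by the de Rham numbers of the special fiber, and they constructed examples in which the inequality is strict. For fiber powers the two sides have different orders of growth.

\begin{cor}[Corollary \ref{cor: torsion}]
Let $\cX\to\cS$ be a smooth morphism of smooth proper $W(\overline{\bF}_p)$-schemes whose special fiber $X\to S$ is admissible with big Griffiths bundle. The minimal number of generators of the torsion submodule of $H^*_{\cris}(X^n)$ grows like $n^{m/2}b^n$, whereas $\dim H^*(\cX^n(\bC),\bF_p)=O(b^n)$.
\end{cor}

\subsection{Proof of Theorem \ref{intro: main}.}
The Leray spectral sequence reduces the problem to the Higgs cohomology of $E^{\otimes n}$ and the de Rham cohomology of $H^{\otimes n}$. Both have the form $\Ext^*_R(\cO_S,V^{\otimes n})$, where $R$ is either $\Sym T_S$ or the sheaf $\cD_S$ of crystalline differential operators. The computation has three steps.

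First, the cohomology of $V^{\otimes n}$ along a proper subvariety of $S$ is of smaller order than $n^{m/2}b^n$. Hence, to leading order, $\dim\Ext^*_R(M,V^{\otimes n})$ depends only on the generic fiber of the $R$-module $M$.

Second, in characteristic $p$ the $p$th power of a derivation is again a derivation. It follows that at the generic point there are $m$ central elements of $R$ that kill all tensor powers of $V$ and cut out a finite-dimensional quotient $P$. For a suitable choice of these elements, high tensor powers of $V$ are almost entirely free over $P$. A Koszul complex then gives
\[
\dim\Ext^*_R(\cO_S,V^{\otimes n})=\frac{2^m}{\dim P}\,h^*(V^{\otimes n})+o(n^{m/2}b^n).
\]

Third, Katz's formula for the $p$-curvature \cite{Katz} shows that the center of $P$ for $H$ is at least as large as the whole of $P$ for $E$. The Azumaya property of $\cD_S$ \cite{BMR} contributes a further factor $p^m$ to $\dim P$.

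Several ingredients are known in other settings. The estimate in Lemma \ref{lm: Lipschitz} is of the kind underlying K\"uronya's asymptotic cohomological functions \cite{Kur}. Probabilistic limit theorems were applied to slopes of tensor and symmetric powers by Faltings and W\"ustholz \cite{FW} and by Chen \cite{Chen}. The near-freeness of tensor powers of a faithful module is classical for finite groups, see \cite{BK,BS}. For Higgs fields and connections of small nilpotence order, Ogus and Vologodsky \cite{OV} compare Higgs and de Rham cohomology. High tensor powers lie outside their range.

The work closest to ours is that of Petrov. Besides \cite{Pet23}, he has announced liftable examples with non-degenerate (logarithmic) Hodge-to-de Rham spectral sequence, obtained by comparing Steenrod operations on the two theories \cite{PetTalk}. Without the requirement of liftability, Cheng \cite{Cheng} has produced non-zero differentials on every page. Our argument uses neither Steenrod operations nor classifying stacks.

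The method has limitations. It gives no estimate for the least $n$ at which degeneration fails, so it does not recover the optimal dimension $p+1$ of \cite{Pet23}. For $m\geq2$ we do not know whether conditions (b)--(d), which serve only to control the Leray spectral sequence, can be removed. We also do not treat period maps with positive-dimensional generic fibers.

\subsection*{Notation.}
In Sections \ref{sec: coherent}--\ref{sec: fiber powers}, $S$ is a smooth connected projective variety of dimension $m\geq1$ over $k$, with generic point $\eta$, function field $K$ and absolute Frobenius $F$. The letter $V$ denotes a vector bundle on $S$ of rank $b\geq2$ whose determinant is torsion in $\Pic(S)$. We put
\[
N_n=n^{m/2}b^n.
\]
Implied constants never depend on $n$. Picard groups are written additively when convenient, and $\bE$ denotes expectation.

\section{Preliminaries on coherent cohomology of tensor powers}\label{sec: coherent}

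This section estimates $h^*(V^{\otimes n})$. No connection or Higgs field is involved yet.

\subsection{Upper bounds.}

\begin{lm}\label{lm: Lipschitz}
Let $G$ be a coherent sheaf on a projective $k$-scheme $Z$, with support of dimension at most $s$. Let $\Gamma\subset\Pic(Z)$ be a finitely generated subgroup, and fix a norm on $\Gamma\otimes\bR$. There is a constant $C$ such that for all $i$ and all $L,L'\in\Gamma$:
\begin{enumerate}
\item $h^i(G\otimes L)\leq C(1+\|L\|)^s$;
\item if $s\geq1$, then
$|h^i(G\otimes L)-h^i(G\otimes L')|\leq C(1+\|L-L'\|)(1+\|L\|+\|L'\|)^{s-1}$.
\end{enumerate}
\end{lm}

\begin{proof}
Part (1) is clear for $s=0$. For $s\geq1$ it follows from (2) with $L'=\cO_Z$. So it suffices to deduce (2) from (1) in dimension $s-1$.

Enlarging $\Gamma$, we may assume that it is generated by very ample bundles $A_1,\dots,A_r$. A general section of $A_j$ gives an exact sequence $0\to G\otimes A_j^{-1}\to G\to G_j\to0$ with $G_j$ supported in dimension at most $s-1$. Therefore replacing $L$ by $L-A_j$ changes $h^i(G\otimes L)$ by $O((1+\|L\|)^{s-1})$. One can pass from $L$ to $L'$ in $O(1+\|L-L'\|)$ steps of the form $\pm A_j$. Along the way the norm stays $O(1+\|L\|+\|L'\|)$, which proves (2).
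\end{proof}

For $G\in D^b_{\mathrm{coh}}(S)$, let $\rk G$ be the sum of the generic ranks of its cohomology sheaves.

\begin{lm}\label{lm: generic}
Let $G\in D^b_{\mathrm{coh}}(S)$.
\begin{enumerate}
\item If $G$ is supported in dimension at most $s$, then $h^*(G\otimes V^{\otimes n})=O(n^{s/2}b^n)$.
\item In general, $h^*(G\otimes V^{\otimes n})=\rk G\cdot h^*(V^{\otimes n})+O(n^{(m-1)/2}b^n)$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) We use induction on $s$. The function $h^*$ is subadditive in exact triangles, so by d\'evissage we may take $G=\cO_Z$ with $Z\subset S$ integral of dimension $s$. Let $\pi:\widetilde Z\to Z$ be the closure of a rational section of the bundle of complete flags in $V|_Z$. The cone of $\cO_Z\to R\pi_*\cO_{\widetilde Z}$ is supported in dimension less than $s$. It is thus enough to bound the cohomology of $\pi^*V^{\otimes n}$ on $\widetilde Z$.

The bundle $\pi^*V$ has a filtration with line bundle quotients $L_1,\dots,L_b$. Let $\Gamma$ be the group they generate, and note that $\sum L_i=0$ in $\Gamma\otimes\bR$. The bundle $\pi^*V^{\otimes n}$ has a filtration whose quotients are the line bundles $\xi_n=L_{i_1}+\dots+L_{i_n}$, indexed by all words $(i_1,\dots,i_n)$. For a uniformly random word, the image of $\xi_n$ in $\Gamma\otimes\bR$ is a sum of $n$ independent bounded vectors of mean zero. Hence $\bE(1+\|\xi_n\|)^s=O(n^{s/2})$, and Lemma \ref{lm: Lipschitz}(1) gives the claim.

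(2) Choose an ample effective divisor $D$ such that the cohomology sheaves of $G$ are free on the affine scheme $S\setminus D$. On this open set $G$ is isomorphic to a complex $G'=\bigoplus_i\cO_S^{r_i}[-i]$ with $\sum r_i=\rk G$. For large $j$ the isomorphism extends to a morphism $G'(-jD)\to G$. The cones of this morphism and of $G'(-jD)\to G'$ are supported on $D$, so (1) applies to them.
\end{proof}

\subsection{A lower bound.}

\begin{pr}\label{pr: lower}
Suppose that $V$ has a decreasing filtration by subbundles such that $\lambda=\bigotimes_w\det(\gr^wV)^{\otimes w}$ is big. Then $\liminf_n h^*(V^{\otimes n})/N_n>0$.
\end{pr}

\begin{proof}
As above, choose a projective birational morphism $\pi:\widetilde S\to S$ from an integral scheme such that the filtration on $\pi^*V$ refines to one with line bundle quotients $L_1,\dots,L_b$. Let $w_i$ be the index of the graded piece in which $L_i$ occurs, so that $\pi^*\lambda=\sum w_iL_i$. By Lemma \ref{lm: generic}(2) for $G=R\pi_*\cO_{\widetilde S}$, it suffices to bound $h^0(\widetilde S,\pi^*V^{\otimes n})$ from below.

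By Kodaira's lemma, $e\pi^*\lambda=A+B$ for some integer $e>0$, an ample divisor $A$ and an effective Cartier divisor $B$. Let $\Gamma$ be generated by $A$ and the $L_i$. Let $\bar w$ and $v$ be the mean and the variance of $w_1,\dots,w_b$. We have $v>0$, since $\lambda$ is not torsion. For a uniformly random word $(i_1,\dots,i_n)$ put
\[
\xi_n=\sum_{j=1}^nL_{i_j},\qquad \zeta_n=\frac1{ebv}\sum_{j=1}^n(w_{i_j}-\bar w).
\]
Both have mean zero, and the normalization gives $\bE(\zeta_1\xi_1)=\bE(\zeta_1^2)\cdot(A+B)$ in $\Gamma\otimes\bR$. By the central limit theorem, $(\xi_n,\zeta_n)/\sqrt n$ converges in law to a Gaussian vector $(\xi,\zeta)$, and each of its moments stays bounded. The covariance just computed shows that $\xi'=\xi-\zeta\cdot(A+B)$ is independent of $\zeta$.

Fix $t>0$ and put $\ell=\lfloor t\sqrt n\rfloor$. The words with $\zeta_n\geq t\sqrt n$ index the line bundle quotients of one step of the tensor product filtration on $\pi^*V^{\otimes n}$. The twist of this step by $-\ell B$ is still a subsheaf of $\pi^*V^{\otimes n}$. Since $h^0-h^1$ is superadditive in short exact sequences,
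\[
h^0(\pi^*V^{\otimes n})\geq b^n\,\bE\bigl(\mathbf 1_{\zeta_n\geq t\sqrt n}\cdot(h^0-h^1)(\xi_n-\ell B)\bigr).
\]
We have $(h^0-h^1)(\ell A)=\alpha\ell^m+O(\ell^{m-1})$ with $\alpha>0$. Put $\Delta_n=\|\xi_n-\ell(A+B)\|$. By Lemma \ref{lm: Lipschitz}(2),
\[
(h^0-h^1)(\xi_n-\ell B)\geq(h^0-h^1)(\ell A)-C(1+\Delta_n)(1+\ell+\Delta_n)^{m-1},
\]
with $C$ independent of $n$ and $t$. Bounded moments allow us to pass to the limit:
\begin{equation}\label{eq: Gaussian}
\liminf_n\frac{h^0(\pi^*V^{\otimes n})}{N_n}\geq
\bE\Bigl(\mathbf 1_{\zeta\geq t}\cdot\bigl(\alpha t^m-C\Delta(t+\Delta)^{m-1}\bigr)\Bigr),
\end{equation}
where $\Delta=\|(\zeta-t)(A+B)+\xi'\|$.

Conditionally on $\zeta\geq t$, the variable $\zeta-t$ is stochastically dominated by the unconditioned $|\zeta|$, and the law of $\xi'$ is unchanged. So the conditional moments of $\Delta$ are bounded independently of $t$. The right side of (\ref{eq: Gaussian}) is therefore the probability of $\zeta\geq t$ times $\alpha t^m+O(t^{m-1})$. This is positive for large $t$.
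\end{proof}

\subsection{The case of a curve.}

\begin{definition}\label{def: sigma}
Let $m=1$. For large $e$ the Harder--Narasimhan filtration of $F^{e*}V$ has strongly semistable quotients \cite[Theorem 2.7]{Langer}. Write its slopes, counted with multiplicity, as $p^e\mu_1,\dots,p^e\mu_b$. The $\mu_i$ do not depend on $e$, and their sum is zero. We put $\sigma(V)=(\frac1b\sum\mu_i^2)^{1/2}$.
\end{definition}

\begin{pr}\label{pr: curve}
If $m=1$, then $h^*(V^{\otimes n})=\sigma(V)\sqrt{2n/\pi}\;b^n+o(N_n)$.
\end{pr}

\begin{proof}
Any bundle $U$ on $S$ with Harder--Narasimhan slopes $\nu_i$, counted with multiplicity, satisfies
\begin{equation}\label{eq: slopes}
h^*(U)=\sum|\nu_i|+O(\rk U),
\end{equation}
with a constant depending only on the genus $g$ of $S$. Indeed, the step of the filtration with slopes greater than $2g$ has no $H^1$. Every remaining semistable quotient has $h^0$ at most $2g+1$ times its rank, because its slope becomes negative after twisting down by $2g+1$ points. Riemann--Roch now gives $h^0(U)=\sum\max(\nu_i,0)+O(\rk U)$, and then (\ref{eq: slopes}).

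Tensor products of strongly semistable bundles are semistable \cite[Theorem 3.23]{RR}. So the slopes of $F^{e*}V^{\otimes n}$ are the numbers $p^e(\mu_{i_1}+\dots+\mu_{i_n})$. Lemma \ref{lm: generic}(2) for $G=F^e_*\cO_S$ gives $h^*(F^{e*}V^{\otimes n})=p^eh^*(V^{\otimes n})+O(b^n)$. Hence
\[
h^*(V^{\otimes n})=b^n\,\bE|\mu_{i_1}+\dots+\mu_{i_n}|+O(b^n),
\]
and the central limit theorem finishes the proof.
\end{proof}

\section{Tensor powers at the generic point}\label{sec: generic}

Here we show that, over the function field $K$, high tensor powers of a nilpotent Higgs bundle or connection are almost free over one finite-dimensional algebra. This is the step that has no analog in characteristic zero.

\subsection{Commuting nilpotent operators.}
A polynomial in $t_1,\dots,t_m$ is \emph{additive} if it is a linear combination of the monomials $t_i^{p^j}$ with $j\geq0$.

\begin{lm}\label{lm: generators}
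Let $K_0$ be a field of characteristic $p$. Let $\cN$ be a $K_0$-vector space of additive polynomials in $K_0[t_1,\dots,t_m]$ that is closed under $p$th powers. Then the ideal $(\cN)$ is generated by $m$ elements of $\cN$.
\end{lm}

\begin{proof}
Let $K_0\{\tau\}$ be the twisted polynomial ring with $\tau a=a^p\tau$. Additive polynomials form a free left module of rank $m$ over it, with $\tau$ acting as the $p$th power. By the division algorithm, every left ideal of $K_0\{\tau\}$ is principal. This does not require $K_0$ to be perfect. So the submodule $\cN$ has $m$ generators, and they generate the ideal $(\cN)$.
\end{proof}

Let $U$ be a $K$-vector space of dimension $b$ with commuting nilpotent operators $t_1,\dots,t_m$. Let $\cN$ be the space of additive polynomials that vanish on these operators, and let $\rho$ be the dimension of the span of all $t_i^{p^j}$ in $\End_K(U)$. Put $u=K[t_1,\dots,t_m]/(\cN)$.

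We let the $t_i$ act on tensor products by the Leibniz rule. Additive polynomials are primitive for the corresponding coproduct. Hence $u$ is a Hopf algebra, and every $U^{\otimes n}$ is a $u$-module.

\begin{lm}\label{lm: free}
The algebra $u$ is local of dimension $p^\rho$. The $u$-module $U^{\otimes n}$ is the direct sum of a free module and a module of dimension $o(b^n)$.
\end{lm}

\begin{proof}
The algebra is local because $t_i^{p^j}\in\cN$ for large $j$. Choose additive polynomials $y_1,\dots,y_\rho$ that form a basis of all additive polynomials modulo $\cN$. They generate $u$, and each $y_i^p$ is a linear combination of them in $u$. So the monomials $y^a$ with $0\leq a_i<p$ span $u$.

We claim that every non-trivial linear combination of these monomials acts non-trivially on some $U^{\otimes n}$. The operators $1,y_1,\dots,y_\rho$ on $U$ are linearly independent, because every linear combination of the $y_i$ is nilpotent. Choose functionals $\phi_i$ on $\End_K(U)$ with $\phi_i(1)=0$ and $\phi_i(y_j)=\delta_{ij}$. Let $y^c$ be a monomial of maximal total degree $|c|$ occurring in the combination, and consider the functional $\bigotimes_i\phi_i^{\otimes c_i}$ on $\End_K(U^{\otimes|c|})$.

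Expand the action of a monomial $y^a$ with $|a|\leq|c|$ by the Leibniz rule. The functional kills every term that acts as the identity on some tensor factor. Its value on $y^a$ is therefore $\prod c_i!\neq0$ if $a=c$, and zero otherwise. This proves the claim. In particular $\dim u=p^\rho$.

By Lemma \ref{lm: generators}, $u$ is a complete intersection. So it is self-injective and has one-dimensional socle. By the claim, the socle acts non-trivially on a vector of $U^{\otimes e}$ for some $e\geq1$. That vector generates a free submodule, which splits off: $U^{\otimes e}\simeq u\oplus Q$ with $\dim Q<b^e$. Over a Hopf algebra, the tensor product of a free module with any module is free. Thus $U^{\otimes(je+i)}$ is the direct sum of a free module and $Q^{\otimes j}\otimes U^{\otimes i}$, which proves the lemma.
\end{proof}

\subsection{Higgs fields and connections.}
We treat two cases in parallel. In the \emph{Higgs case}, $R=\Sym T_S$ and $V$ carries an integrable Higgs field $\theta$. In the \emph{de Rham case}, $R=\cD_S$ is the sheaf of crystalline differential operators and $V$ carries an integrable connection $\nabla$. In both cases $V$, its dual and their tensor powers are left $R$-modules.

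Fix a separating transcendence basis $x_1,\dots,x_m$ of $K/k$, with dual derivations $\partial_1,\dots,\partial_m$. Define central elements $t_i\in R_\eta$ and a subfield $K_0\subset K$ by
\[
t_i=\partial_i,\ \ K_0=K\quad\text{(Higgs case)},\qquad t_i=\partial_i^p,\ \ K_0=K^p\quad\text{(de Rham case)}.
\]
The center of $R_\eta$ is $K_0[t_1,\dots,t_m]$. In the de Rham case $R_\eta$ is an Azumaya algebra of rank $p^{2m}$ over its center, and $R_\eta/(t_1,\dots,t_m)=\End_{K^p}(K)$ \cite[\S2.2]{BMR}.

The $t_i$ act on $V_\eta$ by commuting $K$-linear operators, namely the components of the Higgs field or of the $p$-curvature. They act on tensor products by the Leibniz rule.

\begin{definition}\label{def: rho}
We call $V$ \emph{nilpotent} if the $t_i$ act nilpotently on $V_\eta$. We let $\rho(V)$ be the dimension of the $K$-span of the operators $t_i^{p^j}$, for $1\leq i\leq m$ and $j\geq0$, in $\End_K(V_\eta)$. We put
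\[
\kappa(V)=p^{\rho(V)}\quad\text{(Higgs case)},\qquad\kappa(V)=p^{m+\rho(V)}\quad\text{(de Rham case)}.
\]
\end{definition}

\begin{pr}\label{pr: generic}
Let $V$ be nilpotent. There are central elements $z_1,\dots,z_m\in R_\eta$ with the following properties.
\begin{enumerate}
\item They annihilate $V_\eta^{\otimes n}$ for all $n$.
\item Their Koszul complex resolves $P=R_\eta/(z_1,\dots,z_m)$, and $\dim_KP=\kappa(V)$.
\item There are isomorphisms of $R_\eta$-modules $(V_\eta^\vee)^{\otimes n}\simeq P^{\oplus r_n}\oplus Q_n$ with $\dim_KQ_n=o(b^n)$.
\end{enumerate}
\end{pr}

\begin{proof}
Apply the preceding subsection to $U=V_\eta^\vee$. An additive polynomial acts on $V^\vee_\eta$ by minus the transpose of its action on $V_\eta$. So $\cN$ and $\rho$ are the same for these two spaces.

The space $\cN$ is spanned over $K$ by $\cN_0=\cN\cap K_0[t_1,\dots,t_m]$. This is trivial in the Higgs case. In the de Rham case the operators $t_i^{p^j}$ are horizontal elements of $\End_K(V_\eta)$. Horizontal elements that are linearly independent over the field of constants $K^p$ remain so over $K$, which gives the assertion.

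Let $z_1,\dots,z_m\in\cN_0$ be given by Lemma \ref{lm: generators}. They satisfy (1). The algebra $u_0=K_0[t_1,\dots,t_m]/(z_1,\dots,z_m)$ satisfies $u_0\otimes_{K_0}K=u$, so it is local of dimension $p^{\rho(V)}$ over $K_0$. Hence the Koszul complex of the $z_i$ resolves $u_0$. Since $R_\eta$ is free over its center, of rank $1$ or $p^{2m}$, and $[K:K^p]=p^m$, we obtain (2).

In the Higgs case $P=u$, and (3) is Lemma \ref{lm: free}. In the de Rham case $P$ is an Azumaya algebra over the Artin local ring $u_0$. It splits over the residue field, so $P\simeq\mathrm{Mat}_{p^m}(u_0)$. The $P$-module $U^{\otimes n}$ is therefore the module of columns $M_n^{\oplus p^m}$ for some $u_0$-module $M_n$.

A free $u$-module is free over $u_0$. By Lemma \ref{lm: free} and the Krull--Schmidt theorem, $M_n$ is the sum of a free $u_0$-module and a module of dimension $o(b^n)$. Each free summand of $M_n$ of rank $p^m$ gives a copy of $P$ in $U^{\otimes n}$. Fewer than $p^m$ copies of $u_0$ are left over, and they contribute $O(1)=o(b^n)$ to $\dim Q_n$.
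\end{proof}

\section{Higgs and de Rham cohomology of tensor powers}\label{sec: global}

We keep the two cases of the previous section and pass from the generic point to $S$. For an $R$-module $U$ that is a vector bundle, let $\Omega^\bullet(U)$ be its Higgs or de Rham complex, with terms $\Omega^i_S\otimes U$. The Koszul, respectively Spencer, resolution of $\cO_S$ gives
\[
H^j(S,\Omega^\bullet(U))=\Ext^j_R(\cO_S,U).
\]
These groups vanish unless $0\leq j\leq2m$.

\begin{thm}\label{thm: coefficients}
If $V$ is nilpotent, then
\[
h^*(\Omega^\bullet(V^{\otimes n}))=\frac{2^m}{\kappa(V)}\,h^*(V^{\otimes n})+o(N_n).
\]
\end{thm}

By a coherent $R$-module we mean an $\cO_S$-quasi-coherent, locally finitely generated left $R$-module. For a bounded complex $M$ of such modules put
\[
\varphi_n(M)=\sum_{j=0}^{2m}\dim\Ext^j_R(M,V^{\otimes n}).
\]
This function is additive in direct sums and subadditive in short exact sequences.

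\begin{lm}\label{lm: torsion}
Let $M$ and $M'$ be coherent $R$-modules.
\begin{enumerate}
\item If $M_\eta=0$, then $\dim\Ext^j_R(M,V^{\otimes n})=o(N_n)$ for every $j$.
\item If $M_\eta\simeq M'_\eta$ as $R_\eta$-modules, then $\varphi_n(M)=\varphi_n(M')+o(N_n)$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) We use induction on $j$, for all $M$ at once. The case $j<0$ is trivial. Choose a coherent $\cO_S$-submodule $G\subset M$ that generates $M$. It gives an exact sequence
\[
0\to M_1\to R\otimes_{\cO_S}G\to M\to0.
\]
As $R$ is noetherian, $M_1$ is coherent, and its generic fiber is zero. As $R$ is flat over $\cO_S$, we have $\Ext^j_R(R\otimes G,V^{\otimes n})=\Ext^j_{\cO_S}(G,V^{\otimes n})$. This space has dimension $o(N_n)$ by Lemma \ref{lm: generic}(1), applied to the derived dual of $G$. By induction $\Ext^{j-1}_R(M_1,V^{\otimes n})$ has dimension $o(N_n)$ too. The long exact sequence gives the claim.

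(2) Let $M''\subset M\oplus M'$ be the preimage of the graph of the given isomorphism. The kernels and cokernels of $M''\to M$ and $M''\to M'$ have zero generic fiber. Apply (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: coefficients}]
Write $\kappa=\kappa(V)$, and put
\[
a_n=\varphi_n(\cO_S)=h^*(\Omega^\bullet(V^{\otimes n})),\qquad c_n=h^*(V^{\otimes n}).
\]
We have $a_n\leq\sum_ih^*(\Omega^i_S\otimes V^{\otimes n})$. By Lemma \ref{lm: generic}(1), there is thus a constant $C$ with $a_n+2^mc_n\leq CN_n$ for all $n\geq1$.

Take $z_i$, $P$, $r_n$ and $Q_n$ from Proposition \ref{pr: generic}. Choose an effective divisor $D$ such that every $z_i$ is a global section of $\cO_S(pD)\otimes R$. The sheaf $\cO_S(pD)$ is locally generated by a $p$th power, which is central in $R_\eta$. So the $z_i$ define a Koszul complex $\Kos$ of locally free left $R$-modules, whose term in degree $-i$ is $(\cO_S(-ipD)\otimes R)^{\oplus\binom mi}$.

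The $z_i$ annihilate $V^{\otimes n}$. Therefore the complex $\mathcal Hom_R(\Kos,V^{\otimes n})$ has zero differential, and Lemma \ref{lm: generic}(2) gives
\[
\varphi_n(\Kos)=\sum_{i=0}^m\binom mi\,h^*(V^{\otimes n}(ipD))=2^mc_n+o(N_n).
\]
The module $\mathcal P=\mathcal H^0(\Kos)$ has generic fiber $P$, and the other cohomology sheaves of $\Kos$ have zero generic fiber. By Lemma \ref{lm: torsion}(1),
\begin{equation}\label{eq: P}
\varphi_n(\mathcal P)=2^mc_n+o(N_n).
\end{equation}

Now fix $e\geq1$ and put $q_e=\dim_KQ_e$, so that $r_e\kappa=b^e-q_e$. Let $\mathcal Q$ be a quotient of the $R$-module $(V^\vee)^{\otimes e}$ with generic fiber $Q_e$. The $t_i$ act nilpotently on $Q_e$, and the only simple module over $R_\eta/(t_1,\dots,t_m)$ is $K$. So $\mathcal Q$ has a filtration with $q_e$ quotients, each generically isomorphic to $\cO_S$. Lemma \ref{lm: torsion} gives
\begin{equation}\label{eq: Q}
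0\leq\varphi_n(\mathcal Q)\leq q_ea_n+o(N_n).
\end{equation}

By adjunction, $a_{n+e}=\varphi_n((V^\vee)^{\otimes e})$. The modules $(V^\vee)^{\otimes e}$ and $\mathcal P^{\oplus r_e}\oplus\mathcal Q$ have the same generic fiber. So Lemma \ref{lm: torsion}(2) and (\ref{eq: P}) yield
\[
a_{n+e}=\frac{2^m}{\kappa}(b^e-q_e)c_n+\varphi_n(\mathcal Q)+o(N_n).
\]
On the other hand, $c_{n+e}=b^ec_n+o(N_n)$ by Lemma \ref{lm: generic}(2). Combining these with (\ref{eq: Q}),
\[
\Bigl|a_{n+e}-\frac{2^m}{\kappa}c_{n+e}\Bigr|\leq q_e(a_n+2^mc_n)+o(N_n)\leq Cq_eN_n+o(N_n).
\]
Since $N_{n+e}\geq b^eN_n$, it follows that
\[
\limsup_{n\to\infty}\frac{|a_n-2^mc_n/\kappa|}{N_n}\leq C\,\frac{q_e}{b^e}.
\]
The constant $C$ does not depend on $e$, and $q_e/b^e\to0$ as $e\to\infty$.
\end{proof}

\section{Applications to fiber powers}\label{sec: fiber powers}

Throughout this section $f:X\to S$ is an admissible family. By Serre duality $E\simeq E^\vee$, so $\det H\simeq\det E$ is torsion. Also $b\geq2$. We may therefore take $V=E$ in the Higgs case and $V=H$ in the de Rham case. We write $V^q$ for $E^q$ or $H^q$ accordingly.

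\subsection{The Leray spectral sequence.}
Let $Y=X^n$, with structure map $f_n:Y\to S$. Give $\Omega^\bullet_Y$ the zero differential in the Higgs case and the de Rham differential in the de Rham case. For an $R$-module $U$ that is a vector bundle, we have the Higgs or de Rham complex $\Omega^\bullet_Y\otimes f_n^*U$ of the pullback of $U$. Filter it by the number of factors coming from $\Omega^1_S$.

Consider the spectral sequence of sheaves for $Rf_{n*}$ of this filtered complex. Its first page has rows $\Omega^\bullet(V_Y^q\otimes U)$, where $V_Y^q$ is the relative cohomology of $Y$ in degree $q$. This is the construction of the Gauss--Manin connection and of the Kodaira--Spencer field in \cite{KO} and \cite[\S1]{Katz}. By the K\"unneth formula, $V^q_Y$ is the degree $q$ part of $V^{\otimes n}$.

The d\'ecalage of the filtration \cite[1.3.3]{HodgeII} has these rows, shifted by $q$, as its graded pieces. Taking cohomology on $S$ gives the Leray spectral sequence
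\begin{equation}\label{eq: Leray}
\mathsf E_2^{a,q}(Y,U)=H^a(S,\Omega^\bullet(V_Y^q\otimes U))\Longrightarrow H^{a+q}(Y,\Omega_Y^\bullet\otimes f_n^*U).
\end{equation}
It is concentrated in the range $0\leq a\leq2m$. It is natural in $Y$ and $U$ and compatible with cup products.

\begin{pr}\label{pr: Leray}
We have
\[
h_{\Hdg}(X^n)=h^*(\Omega^\bullet(E^{\otimes n}))+O(b^n),\qquad h_{\dR}(X^n)=h^*(\Omega^\bullet(H^{\otimes n}))+O(b^n).
\]
In cases \textup{(b)}, \textup{(c)} and \textup{(d)} of Definition \ref{def: admissible} the error terms vanish.
\end{pr}

\begin{proof}
We have to bound the differentials of (\ref{eq: Leray}) for $U=\cO_S$. Let $\iota_q\in\mathsf E_2^{0,q}(X,(V^q)^\vee)$ be the identity of $V^q$. For $\mathbf q=(q_1,\dots,q_n)$ put $V^{\mathbf q}=V^{q_1}\otimes\dots\otimes V^{q_n}$. The external product
\[
\iota_{\mathbf q}=\iota_{q_1}\cdots\iota_{q_n}\in\mathsf E_2^{0,|\mathbf q|}(X^n,(V^{\mathbf q})^\vee)
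\]
is, up to sign, the identity of the summand $V^{\mathbf q}$ of $V^{\otimes n}$.

Suppose that all $\iota_q$ are permanent cycles. Then so are all $\iota_{\mathbf q}$. A class $x\in H^a(S,\Omega^\bullet(V^{\mathbf q}))$ can be viewed in the bottom row $\mathsf E_2^{a,0}(X^n,V^{\mathbf q})$, where it is a permanent cycle. Multiplying it by $\iota_{\mathbf q}$ and contracting the coefficients gives $\pm x\in\mathsf E_2^{a,|\mathbf q|}(X^n,\cO_S)$. These classes span the second page, so all differentials vanish.

We check this hypothesis in cases (b) and (c). In case (b), $\iota_0$ lies in the bottom row. The only possible differential on $\iota_1$ lands in the bottom row, which injects into the abutment because $f$ has a section. Finally, $V^2\simeq\cO_S$ is generated by the restriction of the Chern class of the section, so $\iota_2$ is a permanent cycle.

In case (c), cup product with $c_1(L)$ acts on $\mathsf E_r(X,U)$, commutes with the differentials, and satisfies hard Lefschetz on the second page. Deligne's argument with the primitive decomposition \cite[Th\'eor\`eme 1.5]{Del68} shows that this spectral sequence degenerates, for every $U$.

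In case (d) we use Lieberman's trick. Multiplication by an integer $s$ on the abelian scheme $X^n$ acts on the row $q$ by $s^q$. Take $s$ to be a primitive root modulo $p$. A differential lowers $q$ by an integer between $1$ and $2m-1<p-1$, so it vanishes.

In case (a) the only differentials are $d_2:\mathsf E_2^{0,q}\to\mathsf E_2^{2,q-1}$. For an effective divisor $D$, give $\cO_S(pD)$ the zero Higgs field or the canonical connection. Then $\cO_S\to\cO_S(pD)$ is $R$-linear. For any $U$, the space $H^2(S,\Omega^\bullet(U(pD)))$ is a quotient of $H^1(S,\Omega^1_S\otimes U(pD))$, so it vanishes when $\deg D$ is large. We can therefore fix $D$, independent of $n$, such that every $d_2\iota_q$ dies when the coefficients are twisted by $pD$.

By the Leibniz rule, $d_2\iota_{\mathbf q}$ is a sum of $n$ products, each containing a factor $d_2\iota_{q_j}$. So it also dies after a single twist by $pD$. Every $x\in H^0(S,\Omega^\bullet(V^{\mathbf q}))$ is, up to sign, the image of $\iota_{\mathbf q}$ under the map of coefficients $x:(V^{\mathbf q})^\vee\to\cO_S$. Hence the image of $d_2$ on $\mathsf E_2(X^n,\cO_S)$ lies in the kernel of
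\[
H^2(S,\Omega^\bullet(V^{\otimes n}))\to H^2(S,\Omega^\bullet(V^{\otimes n}(pD))).
\]
This kernel is a quotient of $H^1$ of a complex of two torsion sheaves, each of length $pb^n\deg D$. So it has dimension $O(b^n)$.
\end{proof}

\subsection{The $p$-curvature.}
We use the following theorem of Katz \cite[(2.3.2) and Theorem 3.2]{Katz}. Suppose that the sheaves $R^jf_*\Omega^i_{X/S}$ are locally free and that the relative Hodge-to-de Rham spectral sequence degenerates. Then the conjugate filtration of $H^q$ is horizontal, with graded pieces $F^*R^jf_*\Omega^i_{X/S}$ for $i+j=q$. For a local vector field $\partial$, the $p$-curvature $\psi(\partial)$ lowers this filtration by one step. The induced map
\[
F^*R^jf_*\Omega^i_{X/S}\to F^*R^{j+1}f_*\Omega^{i-1}_{X/S}
\]
equals $F^*\theta(\partial)$, up to a sign depending only on $i$ and $j$.

\begin{lm}\label{lm: Katz}
Both $E$ and $H$ are nilpotent, and $\rho(E)\leq\rho(H)$.
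\end{lm}

\begin{proof}
The Higgs field lowers the Hodge degree by one, and the $p$-curvature lowers the conjugate filtration by one. This gives nilpotence.

For each $j\geq0$ choose $I_j\subset\{1,\dots,m\}$ such that the operators $\theta(\partial_i)^{p^j}$ with $i\in I_j$ form a basis of the $K$-span of $\theta(\partial_1)^{p^j},\dots,\theta(\partial_m)^{p^j}$. Operators with different $j$ have different degrees, so $\rho(E)=\sum_j|I_j|$.

We claim that the operators $\psi(\partial_i)^{p^j}$, for $j\geq0$ and $i\in I_j$, are linearly independent over $K$. Given a non-trivial relation $\sum\gamma_{ij}\psi(\partial_i)^{p^j}=0$, let $j$ be the least index with some $\gamma_{ij}\neq0$. Pass to the induced map of degree $-p^j$ on the graded pieces of the conjugate filtration. Terms with a larger index contribute nothing. By Katz's theorem, $\sum_{i\in I_j}\gamma_{ij}F^*\theta(\partial_i)^{p^j}$ vanishes on each graded piece. This is impossible, since extension of scalars along $F:K\to K$ preserves linear independence.
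\end{proof}

\subsection{Comparison of Hodge and de Rham cohomology.}

\begin{thm}\label{thm: main}
For an admissible family,
\[
h_{\Hdg}(X^n)=\frac{2^m\,h^*(E^{\otimes n})}{p^{\rho(E)}}+o(N_n),\qquad
h_{\dR}(X^n)=\frac{2^m\,h^*(H^{\otimes n})}{p^{m+\rho(H)}}+o(N_n).
\]
In particular,
\begin{equation}\label{eq: comparison}
h_{\dR}(X^n)\leq p^{-m}h_{\Hdg}(X^n)+o(N_n).
\end{equation}
If $\lambda$ is big, there are constants $c,C>0$ with $cN_n\leq h_{\dR}(X^n)\leq h_{\Hdg}(X^n)\leq CN_n$ for all $n\geq1$, and $\limsup_nh_{\dR}(X^n)/h_{\Hdg}(X^n)\leq p^{-m}$.
\end{thm}

\begin{proof}
The two formulas follow from Proposition \ref{pr: Leray} and Theorem \ref{thm: coefficients}, which applies by Lemma \ref{lm: Katz}. The Hodge filtration on $H^{\otimes n}$ has associated graded $E^{\otimes n}$, so $h^*(H^{\otimes n})\leq h^*(E^{\otimes n})$. Together with $\rho(E)\leq\rho(H)$ this gives (\ref{eq: comparison}).

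The upper bound $CN_n$ follows from Lemma \ref{lm: generic}(1). If $\lambda$ is big, Proposition \ref{pr: lower} for $H$ with its Hodge filtration gives the lower bound $cN_n$. Dividing (\ref{eq: comparison}) by $h_{\Hdg}(X^n)$ proves the last assertion.
\end{proof}

\begin{cor}\label{cor: curve}
If $m=1$, then
\[
h_{\Hdg}(X^n)=\frac{\sigma(E)}{p^{\rho(E)}}\sqrt{\frac{8n}\pi}\,b^n+o(N_n),\qquad
h_{\dR}(X^n)=\frac{\sigma(H)}{p^{1+\rho(H)}}\sqrt{\frac{8n}\pi}\,b^n+o(N_n).
\]
If some $R^jf_*\Omega^i_{X/S}$ is not strongly semistable of degree $0$, then $h_{\dR}(X^n)<h_{\Hdg}(X^n)$ for all large $n$.
\end{cor}

\begin{proof}
Combine Theorem \ref{thm: main} with Proposition \ref{pr: curve}. The hypothesis of the last assertion says that $\sigma(E)>0$, and then (\ref{eq: comparison}) applies.
\end{proof}

\section{Liftable families}

It remains to apply these results to families that come from characteristic zero. From now on $k=\overline{\bF}_p$.

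\begin{cor}\label{cor: number field}
Let $X\to S$ be a family over a number field as in Theorem \ref{intro: number field}. For all but finitely many primes, its reduction $X_0\to S_0$ over $k$ is admissible, has big Griffiths bundle, and lifts to $W(k)$. Consequently $\limsup_nh_{\dR}(X_0^n)/h_{\Hdg}(X_0^n)\leq p^{-m}$.
\end{cor}

\begin{proof}
In characteristic zero the relative Hodge sheaves are locally free and the relative Hodge-to-de Rham spectral sequence degenerates \cite[Th\'eor\`eme 5.5]{Del68}. An ample line bundle on $X$ satisfies condition (c), by the hard Lefschetz theorem.

The bundle $\lambda$ has semipositive curvature, which is positive wherever the period map is an immersion \cite[Proposition 7.15]{Griffiths}. So $\lambda$ is nef with $\lambda^m>0$. A multiple of it is therefore the sum of an ample and an effective divisor.

All of these properties spread out over a dense open subset of the spectrum of the ring of integers, compatibly with base change. At an unramified prime in this subset, the integral model provides a lift to $W(k)$. Now apply Theorem \ref{thm: main}.
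\end{proof}

For the sharpness of the constant, let $B$ be an indefinite quaternion division algebra over $\bQ$ that is split at $p$. Fix a maximal order $\cO_B$ and a sufficiently small level prime to $p$. The moduli space of abelian surfaces with $\cO_B$-action and this level structure is a smooth projective curve over $W(k)$, see \cite{Buzzard} and \cite[\S4]{DT}. Let $A\to S$ be the universal surface over a connected component of its special fiber. The genus $g$ of $S$ is at least $2$.

\begin{pr}\label{pr: Shimura}
The fiber powers $A^n$ satisfy (\ref{eq: Kuga}). For the product $X=A\times\dots\times A\to S\times\dots\times S$ of $m$ copies of this family, $h_{\dR}(X^n)/h_{\Hdg}(X^n)\to p^{-m}$.
\end{pr}

\begin{proof}
The action of $\cO_B\otimes\bF_p\simeq\mathrm{Mat}_2(\bF_p)$ splits $H^1$ into two copies of a rank $2$ bundle of degree $0$. Its Hodge filtration has a line subbundle $\omega$ with quotient $\omega'$. The Kodaira--Spencer map $\omega\to\omega'\otimes\Omega^1_S$ is an isomorphism, by Serre--Tate theory. Hence $\deg\omega=-\deg\omega'=g-1$.

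We have $H=\Lambda^\bullet H^1$ and $b=16$. The bundle $R^jf_*\Omega^i_{A/S}$ is a sum of $\binom2i\binom2j$ line bundles of degree $(i-j)(g-1)$. Thus the Hodge filtration on each $H^q$ is its Harder--Narasimhan filtration, and it remains so after Frobenius pullback. It follows that
\[
\sigma(H)^2=\sigma(E)^2=\frac{(g-1)^2}{16}\sum_{i,j}\binom2i\binom2j(i-j)^2=(g-1)^2.
\]

The Higgs field and the $p$-curvature act as derivations of the exterior algebras $E$ and $H$, and they have square zero in degree $1$. Their $p$th powers are derivations that vanish on generators, so they are zero. As $\theta\neq0$, Lemma \ref{lm: Katz} gives $\rho(E)=\rho(H)=1$. Corollary \ref{cor: curve} now yields (\ref{eq: Kuga}).

Finally, $X^n$ is the product over $k$ of $m$ copies of $A^n$. Both $h_{\dR}$ and $h_{\Hdg}$ are multiplicative in products, which gives the last assertion.
\end{proof}

This completes the proof of Theorem \ref{intro: number field}. For the final result, fix an embedding $W(k)\hookrightarrow\bC$. For a smooth proper $Y$ over $k$, let $\tau(Y)$ be the minimal number of generators of the torsion submodule of $H^*_{\cris}(Y/W(k))$.

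\begin{cor}\label{cor: torsion}
Let $\cX\to\cS$ be a smooth morphism of smooth proper $W(k)$-schemes whose special fiber $X\to S$ is admissible with big Griffiths bundle. Then
\[
\dim H^*(\cX^n(\bC),\bF_p)=O(b^n),\qquad\tau(X^n)=\tfrac12h_{\dR}(X^n)+O(b^n).
\]
In particular, for large $n$ the number $\tau(X^n)$ lies between positive constant multiples of $n^{m/2}b^n$.
\end{cor}

\begin{proof}
For a smooth proper $W(k)$-scheme, the mod $p$ Betti numbers of the complex fiber are at most the de Rham numbers of the special fiber \cite[Theorem 1.1]{BMS}. Apply this to the fiber of $\cX$ over a $W(k)$-point of $\cS$. It shows that the fibers of $\cX(\bC)\to\cS(\bC)$ have total mod $p$ Betti number at most $b$. For $\cX^n$ the bound is $b^n$.

By the topological Leray spectral sequence, $\dim H^*(\cX^n(\bC),\bF_p)$ is at most $b^n$ times the number of simplices in a fixed triangulation of $\cS(\bC)$. This is the first assertion.

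The rank of $H^*_{\cris}(X^n/W(k))$ is the total rational Betti number of $\cX^n(\bC)$, so it is also $O(b^n)$. The universal coefficient formula gives
\[
h_{\dR}(X^n)=\rk H^*_{\cris}(X^n/W(k))+2\tau(X^n).
\]
This is the second assertion, and the last one follows from Theorem \ref{thm: main}.
\end{proof}

\begin{thebibliography}{BMR08}

\bibitem[BK72]{BK} R.~M.~Bryant and L.~G.~Kov\'acs, \emph{Tensor products of representations of finite groups}, Bull. London Math. Soc. \textbf{4} (1972), 133--135.

\bibitem[BMR08]{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c and D.~Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. \textbf{167} (2008), 945--991.

\bibitem[BMS18]{BMS} B.~Bhatt, M.~Morrow and P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018), 219--397.

\bibitem[BS20]{BS} D.~Benson and P.~Symonds, \emph{The non-projective part of the tensor powers of a module}, J. London Math. Soc. \textbf{101} (2020), 828--856.

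\bibitem[Buz97]{Buzzard} K.~Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. \textbf{87} (1997), 591--612.

\bibitem[Che10]{Chen} H.~Chen, \emph{Convergence des polygones de Harder--Narasimhan}, M\'em. Soc. Math. Fr. \textbf{120} (2010).

\bibitem[Che26]{Cheng} K.~Cheng, \emph{The Hodge-to-de Rham spectral sequence can be arbitrarily non-degenerate in positive characteristic}, arXiv:2610.35243.

\bibitem[Del68]{Del68} P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES \textbf{35} (1968), 107--126.

\bibitem[Del71]{HodgeII} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem[DI87]{DI} P.~Deligne and L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. \textbf{89} (1987), 247--270.

\bibitem[DT94]{DT} F.~Diamond and R.~Taylor, \emph{Non-optimal levels of mod $l$ modular representations}, Invent. Math. \textbf{115} (1994), 435--462.

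\bibitem[FW94]{FW} G.~Faltings and G.~W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. \textbf{116} (1994), 109--138.

\bibitem[Gri70]{Griffiths} P.~Griffiths, \emph{Periods of integrals on algebraic manifolds III}, Publ. Math. IH\'ES \textbf{38} (1970), 125--180.

\bibitem[IY26]{IY} R.~Ishizuka and S.~Yoshikawa, \emph{Hodge--Tate splitting and Akizuki--Nakano vanishing in positive characteristic}, arXiv:2609.00567.

\bibitem[Kat72]{Katz} N.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. \textbf{18} (1972), 1--118.

\bibitem[KO68]{KO} N.~Katz and T.~Oda, \emph{On the differentiation of de Rham cohomology classes with respect to parameters}, J. Math. Kyoto Univ. \textbf{8} (1968), 199--213.

\bibitem[K\"ur06]{Kur} A.~K\"uronya, \emph{Asymptotic cohomological functions on projective varieties}, Amer. J. Math. \textbf{128} (2006), 1475--1519.

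\bibitem[Lan04]{Langer} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004), 251--276.

\bibitem[OV07]{OV} A.~Ogus and V.~Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES \textbf{106} (2007), 1--138.

\bibitem[Pet23a]{Pet23} A.~Petrov, \emph{Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, arXiv preprint, 2023.

\bibitem[Pet23b]{PetTalk} A.~Petrov, \emph{On de Rham cohomology in characteristic $p$}, abstract of a talk at the Conference in Arithmetic Algebraic Geometry in Memory of Jan Nekov\'a\v{r}, October 2023.

\bibitem[Pet25]{Pet25} A.~Petrov, \emph{Decomposition of the de Rham complex for quasi-$F$-split varieties}, arXiv preprint, 2025.

\bibitem[RR84]{RR} S.~Ramanan and A.~Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. \textbf{36} (1984), 269--291.

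\end{thebibliography}

\end{document}
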